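# Exactly Incompressible Deformations on Worsey–Farin Splits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct continuous piecewise linear deformations on Worsey–Farin splits that satisfy the nonlinear constraint $\det\nabla u=1$ on every element. The face points of the split are treated as unknowns and are aligned in the deformed configuration. This gives an explicit local interpolant of optimal order on shape-regular meshes in any dimension. In two and three dimensions we prove that these maps approximate every bi-Lipschitz incompressible deformation, strongly in $W^{1,p}$ and with bounded gradients. Smooth volume-preserving diffeomorphisms do the same, which solves the incompressible Ball–Evans approximation problem for Lipschitz deformations. We deduce convergence of a conforming, exactly incompressible method for finite elasticity.

## 1. Introduction

A finite element method for incompressible flow conserves mass exactly when its velocities are divergence free at every point. Such methods are insensitive to large pressures [19], and the search for them at low polynomial degree continues [9, 21]. Guzmán, Lischke and Neilan [14] built exact sequences on three-dimensional Worsey–Farin splits [29]. In the lowest order case their sequences end with continuous piecewise linear velocities and piecewise constant pressures; see also [11].

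The equation $\operatorname{div}v=0$ is the linearization of the constraint
$$\det\nabla u=1 \tag{1.1}$$
on the deformation $u$ of an incompressible body. Standard methods at finite strain impose (1.1) only weakly [20]. They can then lose stability at loads for which the exact solution is stable, a failure that has been traced to the inexact constraint [1, 2].

There are two obstacles to imposing (1.1) exactly. The first is algebraic. The linear theory works because the equations $\operatorname{div}v=0$ are dependent at the singular edges of the split, and this dependence is lost for (1.1). The second is analytic. Convergence requires the discrete deformations to be dense among the admissible ones, but interpolation and mollification destroy both (1.1) and injectivity. Without the volume constraint, this density question is the Ball–Evans problem, which was raised with finite elements in mind [5].

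In this paper we overcome the first obstacle in every dimension, and the second for Lipschitz deformations in dimensions two and three.

- We let the face points of the split depend on the deformation. Every $C^1$ solution of (1.1) then has an explicit piecewise linear interpolant satisfying (1.1), with optimal error bounds (Theorem 4.1). Its degrees of freedom are the vertex values and one number per face.
- Every bi-Lipschitz solution of (1.1) is a strong $W^{1,p}$ limit of such maps, and also of smooth volume-preserving diffeomorphisms. The gradients stay bounded, there is a rate, and affine boundary values can be preserved (Theorem 5.1).
- For any continuous stored energy, the discrete minima converge to the infimum over Lipschitz incompressible deformations (Theorem 6.1). For a class of polyconvex materials, every smooth stable equilibrium is approximated at the optimal rate by discrete local minimizers, however large the load (Theorem 6.2).

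Deformations with unbounded gradients are not covered. The constant in Theorem 5.1 comes from a compactness argument and is not explicit.

Müller and Šverák [25] approximate sufficiently smooth solutions of (1.1) by piecewise affine ones with infinitely many pieces. Moving volume between adjacent simplices by subdivision is an idea used in [6, 17], where gradient estimates are not the aim. Approximation by smooth volume-preserving maps is known in the uniform norm for homeomorphisms in dimension at most three (see [24]), and in the $C^1$ norm for $C^1$ diffeomorphisms [3]. Planar Sobolev and bi-Lipschitz homeomorphisms are treated in [8, 16, 18], without control of the determinant. We know of no earlier strong approximation theorem for general Lipschitz solutions of (1.1), even in the plane.

Two classical ideas enter the proof of Theorem 5.1. One is Carleson's finiteness argument [7], which Väisälä [28] and Tukia and Väisälä [27] used for uniform approximation by piecewise linear bi-Lipschitz maps. The other is Moser's flow [23]. We arrange the first so that it reduces to mollification wherever the map is nearly affine, and we drive the second by a purely local flux.

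Section 2 fixes notation. Section 3 solves (1.1) around a single face, and Section 4 builds the interpolant. Section 5 treats Lipschitz deformations, and Section 6 applies the results to elasticity. One auxiliary lemma is proved in the appendix.

## 2. Preliminaries

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded connected Lipschitz domain. Whenever a mesh appears, $\Omega$ is a polytope and $\mathcal T_h$ is a shape-regular simplicial triangulation of it, with $h_T=\operatorname{diam}T$ and $h=\max h_T$. A *face* is a simplex of dimension $n-1$. We write $\omega_T$ for the union of $T$ and the elements that share a face with it.

Let $z_T$ be the incenter of $T$. The simplices $K_{T,F}=[z_T,F]$, where $F$ is a face of $T$, form the Alfeld split of $T$. Given a point $m_F$ in the relative interior of each face, we cut $K_{T,F}$ into the $n$ simplices $[z_T,m_F,e]$, where $e$ runs through the $(n-2)$-dimensional subsimplices of $F$. We call the resulting triangulation $\mathcal T_h^{\rm wf}(m)$.

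For an interior face $F=T_1\cap T_2$, let $m_F^0$ be the point where $[z_{T_1},z_{T_2}]$ meets $F$. For a boundary face, let $m_F^0$ be the barycenter. Then $\mathcal T_h^{\rm wf}(m^0)$ is the Worsey–Farin split for $n=3$ and the Powell–Sabin split for $n=2$.

On an interior face, $m_F^0$ is a convex combination of the points where the two inscribed spheres touch $F$. Hence there is $\theta>0$, depending only on $n$ and the shape regularity, such that all barycentric coordinates of all the $m_F^0$ are at least $2\theta$. We call $m=(m_F)$ *admissible* if all barycentric coordinates of each $m_F$ are at least $\theta$, and $m_F=m_F^0$ on boundary faces. Admissible splits are uniformly shape regular.

**Definition 2.1.** The set $\mathcal M_h$ consists of the continuous maps $u:\overline\Omega\to\mathbb R^n$ for which there is an admissible $m$ such that $u$ is affine, with $\det\nabla u=1$, on every simplex of $\mathcal T_h^{\rm wf}(m)$.

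Write $\operatorname{adj}A=(\operatorname{cof}A)^T$. For Lipschitz maps $a,b$, the Piola identity gives, in the sense of distributions,
$$\det\nabla b-\det\nabla a=\operatorname{div}w(a,b),\qquad w(a,b):=\int_0^1\operatorname{adj}\big(\nabla a+t\nabla(b-a)\big)(b-a)\,dt. \tag{2.1}$$
The normal component of $w(a,b)$ on a face involves only the values and tangential derivatives of $a$ and $b$ on that face.

The incompressible deformations with fixed boundary form the class
$$\mathcal A:=\{u\in W^{1,\infty}(\Omega;\mathbb R^n):\ \det\nabla u=1\text{ a.e.},\ u=\mathrm{id}\text{ on }\partial\Omega\}.$$
Other volume-preserving affine boundary values reduce to this case by composition. For $u\in\mathcal A$, let $\bar u$ be its extension by the identity. Ball's invertibility theorem [4, Theorem 2], applied on a large ball, gives the following.

**Lemma 2.2.** *If $u\in\mathcal A$ and $\bar u$ is $L$-Lipschitz, then $\bar u$ is an $L^{n-1}$-bi-Lipschitz homeomorphism of $\mathbb R^n$. In particular, $u$ maps $\overline\Omega$ onto itself.*

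We measure the regularity of a matrix field $B\in L^p(D)$, $1\le p<\infty$, by
$$\mathcal K_p(B,h;D):=\inf_{Z\in C^\infty(\mathbb R^n)}\Big(\|B-Z\|_{L^p(D)}+h\|\nabla Z\|_{L^p(\mathbb R^n)}\Big).$$
We use the same definition when $D=\mathbb R^n$ and $B$ is constant outside a bounded set. This quantity tends to zero with $h$. It is $O(h^s)$ if $D=\Omega$ and $B\in W^{s,p}(\Omega)$ with $0<s\le1$.

## 3. Local Incompressible Maps

Let $F$ be a face, and let $K_i=[z_i,F]$ be the Alfeld simplices that contain it, with volumes $V_i$. Here $i=1,2$ for an interior face and $i=1$ for a boundary face. Let $y$ be continuous on $\bigcup K_i$ and affine on each $K_i$, with gradient $A_i$ and Jacobian $J_i$.

Fix $m$ in the relative interior of $F$, and let $\lambda$ be its hat function on the split of $\bigcup K_i$ at $m$. We consider the maps
$$u=y+\lambda d,\qquad d\in\mathbb R^n .$$

**Theorem 3.1.**

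(i) *Let $F$ be an interior face. Suppose that $J_1,J_2>0$, that*
$$J_1V_1+J_2V_2=V_1+V_2, \tag{3.1}$$
*and that $y(m)$ lies on the segment $[y(z_1),y(z_2)]$. Then $\det\nabla u=1$ on $K_1\cup K_2$ for the choice*
$$u(m)=\frac{V_2\,y(z_1)+V_1\,y(z_2)}{V_1+V_2}. \tag{3.2}$$

(ii) *Let $F$ be a boundary face and $J_1>0$. Then $\det\nabla u=1$ on $K_1$ for the choice $u(m)=y(z_1)+J_1^{-1}(y(m)-y(z_1))$.*

(iii) *Conversely, let $F$ be an interior face and $\det\nabla u=1$ on $K_1\cup K_2$. Then either $d=0$, or the points $y(z_1)$, $y(m)$, $y(z_2)$ are collinear.*

*In* (i) *and* (ii), *for each $i$,*
$$d=(J_i^{-1}-1)\big(y(m)-y(z_i)\big). \tag{3.3}$$

All three parts come from one computation.

**Lemma 3.2.** *We have $\det\nabla u=1$ on $K_i$ if and only if $(\operatorname{adj}A_i)\,d=(1-J_i)(m-z_i)$.*

*Proof.* On each of the $n$ pieces of $K_i$,
$$\det\nabla u=\det(A_i+d\otimes\nabla\lambda)=J_i+\nabla\lambda\cdot(\operatorname{adj}A_i)\,d .$$
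The $n$ values of $\nabla\lambda$ are nonzero normals to the $n$ faces of $K_i$ through $z_i$, so they form a basis of $\mathbb R^n$. Each satisfies $\nabla\lambda\cdot(m-z_i)=\lambda(m)-\lambda(z_i)=1$. The claim follows. ∎

*Proof of Theorem 3.1.* Multiplying the condition of Lemma 3.2 by $A_i$ gives
$$J_i\,d=(1-J_i)\big(y(m)-y(z_i)\big). \tag{3.4}$$
When $J_i\ne0$, this is equivalent to that condition and to (3.3). Part (ii) follows. If $d\ne0$, then (3.4) forces $J_i\ne1$, so both vectors $y(m)-y(z_i)$ are multiples of $d$. This proves (iii).

For (i), the points $y(z_1)$ and $y(z_2)$ lie on opposite sides of $y(F)$, at heights proportional to $J_1V_1$ and $J_2V_2$. By (3.1),
$$y(m)-y(z_1)=\frac{J_1V_1}{V_1+V_2}\big(y(z_2)-y(z_1)\big).$$
Comparison with (3.2) gives $u(m)-y(z_1)=J_1^{-1}(y(m)-y(z_1))$, which is (3.3) for $i=1$. The case $i=2$ is symmetric. ∎

**Remark 3.3.** Let $n=3$. At the aligned point $m_F^0$, only four of the six equations $\operatorname{div}v=0$ around $F$ are independent, because of the relations at singular edges described in [14]. Part (iii) shows how the other two return in the nonlinear problem: if $d\neq0$, the split must be aligned *after* deformation. The two coordinates of $m$ in $F$ are exactly the unknowns needed to achieve this.

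## 4. Degrees of Freedom and Interpolation

We now assemble the local maps of Section 3. Below, $C^1(\overline\Omega)$ consists of the restrictions of $C^1$ maps on $\mathbb R^n$.

**Theorem 4.1.** *Let $n\ge2$, and let $\varphi\in C^1(\overline\Omega;\mathbb R^n)$ satisfy $\det\nabla\varphi=1$ and $|\nabla\varphi|\le L$. Let $\varepsilon_T$ be the oscillation of $\nabla\varphi$ on $\omega_T$. There are $\varepsilon_0>0$ and $C$, depending only on $n$, $L$ and the shape regularity, with the following property. If $\max_T\varepsilon_T\le\varepsilon_0$, there is $\Pi_h\varphi\in\mathcal M_h$ such that:*

(i) *$\Pi_h\varphi=\varphi$ at the vertices of $\mathcal T_h$, and $\Pi_h\varphi|_T$ depends only on $\varphi|_{\omega_T}$;*

(ii) *$h_T^{-1}\|\varphi-\Pi_h\varphi\|_{L^\infty(T)}+\|\nabla(\varphi-\Pi_h\varphi)\|_{L^\infty(T)}\le C\varepsilon_T$;*

(iii) *$\Pi_h\varphi=\varphi$ on every boundary face on which $\varphi$ is affine.*

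In particular, for $\varphi\in W^{2,\infty}$ the error is $O(h^2)$ and the error in the gradient is $O(h)$.

*Proof.* **Step 1: swept volumes.** Let $y_0$ be the piecewise linear interpolant of $\varphi$ on $\mathcal T_h$. For a face $F$ of $T$ with outward unit normal $\nu$, set
$$\sigma_{T,F}:=\int_Fw(y_0,\varphi)\cdot\nu\,dA .$$
On an interior face, $\sigma_{T_1,F}=-\sigma_{T_2,F}$.

On $T$ we have $|\varphi-y_0|\le Ch_T\varepsilon_T$ and $|\nabla(\varphi-y_0)|\le C\varepsilon_T$. Hence $|\sigma_{T,F}|\le C\varepsilon_T|T|$, and $\det\nabla y_0>0$ if $\varepsilon_0$ is small. Integrating (2.1) over $T$ gives
$$|y_0(T)|+\sum_{F\subset\partial T}\sigma_{T,F}=|T|. \tag{4.1}$$

**Step 2: interior points.** Let $x_F$ be the vertex of $T$ opposite $F$. Define $y$ to be continuous and affine on the Alfeld simplices, with $y=y_0$ on the faces and
$$y(z_T):=\sum_{F\subset\partial T}b_{T,F}\,\varphi(x_F),\qquad b_{T,F}:=\frac{|K_{T,F}|-\sigma_{T,F}}{|y_0(T)|}.$$
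By (4.1) the $b_{T,F}$ sum to one, so they are the barycentric coordinates of $y(z_T)$ in $y_0(T)$. Therefore
$$|y(K_{T,F})|=|K_{T,F}|-\sigma_{T,F}. \tag{4.2}$$
The antisymmetry of $\sigma$ now gives (3.1) on every interior face.

Moreover $b_{T,F}=|K_{T,F}|/|T|+O(\varepsilon_T)$, so $y(z_T)=y_0(z_T)+O(h_T\varepsilon_T)$. Thus $y$ satisfies the estimate in (ii), and its Jacobians on $T$ are $1+O(\varepsilon_T)$.

**Step 3: face points.** Let $F$ be an interior face of $T$, and let $a$ be the affine Taylor polynomial of $\varphi$ at a point of $F$. Since $\det\nabla a=1$, the map $a^{-1}$ has a Lipschitz constant bounded in terms of $L$. Hence $a^{-1}\circ y$ moves each vertex of $K_1\cup K_2$ by $O(h_T\varepsilon_T)$.

The segment $[z_1,z_2]$ crosses $F$ at an angle bounded below. It follows that $[y(z_1),y(z_2)]$ crosses $y(F)$ at a point $y(m_F)$ with $|m_F-m_F^0|\le Ch_T\varepsilon_T$. For small $\varepsilon_0$, these points are admissible.

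Let $\lambda_F$ be the hat function of $m_F$, let $d_F$ be given by Theorem 3.1(i) or (ii), and set
$$\Pi_h\varphi:=y+\sum_F\lambda_Fd_F .$$
Each Alfeld simplex carries exactly one of the functions $\lambda_F$, so $\Pi_h\varphi\in\mathcal M_h$. By (3.3), $|d_F|\le Ch_T\varepsilon_T$, which gives (ii). Part (i) is clear from the construction.

If $\varphi$ is affine on a boundary face $F$, then $y_0=\varphi$ on $F$ and $\sigma_{T,F}=0$. Thus $J_1=1$ by (4.2), and $d_F=0$. This proves (iii). ∎

**Remark 4.2.** The construction uses only the vertex values and one swept volume per face, subject to the single equation (4.1) on each element. These are the nonlinear counterparts of the vertex values and face fluxes of a divergence-free piecewise linear field in [14].

## 5. Approximation of Lipschitz Deformations

In this section $n\in\{2,3\}$. Our main result removes the smoothness assumption from Theorem 4.1.

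**Theorem 5.1.** *Let $u:\overline\Omega\to\mathbb R^n$ be $L$-bi-Lipschitz with $\det\nabla u=1$ a.e., and let $1\le p<\infty$.*

(i) *For all small $h$, there is a $C^\infty$ embedding $\varphi_h$ of a neighborhood of $\overline\Omega$ with $\det\nabla\varphi_h=1$. If $\Omega$ is a polytope, there is also an injective $u_h\in\mathcal M_h$. Both $v=\varphi_h$ and $v=u_h$ satisfy*
$$\|\nabla v\|_{L^\infty(\Omega)}\le C,\qquad\|u-v\|_{L^\infty(\Omega)}\le Ch,$$
$$\|\nabla(u-v)\|_{L^p(\Omega)}\le C\big(h+\mathcal K_p(\nabla u,h;\Omega)\big).$$

(ii) *If $u\in\mathcal A$, the maps can be chosen so that $\varphi_h=\mathrm{id}$ near $\partial\Omega$ and $u_h=\mathrm{id}$ on $\partial\Omega$. The estimates then hold with $\mathcal K_p(\nabla\bar u,h;\mathbb R^n)$ in place of $\mathcal K_p(\nabla u,h;\Omega)$.*

*The constant $C$ depends only on $L$, $p$, $\Omega$ and the shape regularity.*

By Lemma 2.2, part (ii) applies to every member of $\mathcal A$. The order in (i) is that of unconstrained piecewise linear approximation. The bound in (ii) also sees the jump of $\nabla\bar u$ across $\partial\Omega$; for smooth $u$, Theorem 4.1 avoids this loss.

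We first replace $u$ by a diffeomorphism with uniform bounds at a given scale, and then correct its Jacobian.

### 5.1. Smoothing with uniform bounds

We need two known results from topology.

**Theorem 5.2.** *Let $O\subset\mathbb R^n$ be open and $S\subset O$ compact.*

(i) *For every $\epsilon>0$ there is $\delta>0$ such that each continuous injection $f:O\to\mathbb R^n$ with $|f-\mathrm{id}|\le\delta$ agrees on $S$ with a homeomorphism $\Theta$ of $\mathbb R^n$ satisfying $|\Theta-\mathrm{id}|\le\epsilon$.*

(ii) *Let $n\le3$, and let $f:O\to\mathbb R^n$ be a continuous injection that is a $C^\infty$ diffeomorphism near $S$. For every $\epsilon>0$ there is a $C^\infty$ embedding $G:O\to\mathbb R^n$ with $G=f$ on $S$ and $|G-f|\le\epsilon$.*

Part (i) is the extension form of the deformation theorem of Edwards and Kirby [10, Theorem 5.1]. Part (ii) is the approximation theorem of Moise and Munkres in relative form. It combines relative piecewise linear approximation [15, 22], in smooth triangulations for which $f$ is piecewise linear near $S$, with the smoothing theory of [26], whose obstruction groups vanish for $n\le3$. Part (ii) is the only reason for the restriction on the dimension.

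Let $\Lambda=(\Lambda_0,\Lambda_1,\dots)$ be a sequence of positive numbers. A map $g$ on an open set is *of class $\Lambda$* if it is smooth, $\Lambda_0$-bi-Lipschitz, and satisfies $|\nabla^kg|\le\Lambda_k$ for all $k\ge1$.

**Lemma 5.3.** *Let $O,O',Q$ be bounded open sets with $\overline{O'}\subset O$. Let $B$ be a closed ball containing the $1$-neighborhood of $O\cup Q$. Given $L$ and $\epsilon>0$, there is $\delta>0$ such that for every $\Lambda$ there is $\Lambda'$ with the following property.*

*Suppose that $u$ is $L$-bi-Lipschitz on $B$, that $g$ is of class $\Lambda$ on $O$, and that $|g-u|\le\delta$ on $O$. Then there is $G$ of class $\Lambda'$ on $O'\cup Q$ with $G=g$ on $O'$ and $|G-u|\le\epsilon$.*

It is essential that $\delta$ does not depend on $\Lambda$.

*Proof.* We first treat one pair $(u_0,g_0)$. By invariance of domain, $u_0(B)$ contains the open ball of radius $1/L$ about $u_0(x)$ for each $x\in O$. So for $\delta<1/L$ the map $f=u_0^{-1}\circ g_0$ is a continuous injection on $O$, and $|f-\mathrm{id}|\le L\delta$.

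Let $S\subset O$ be a compact neighborhood of $\overline{O'}$. If $\delta$ is small, depending only on $O$, $S$, $L$ and $\epsilon$, Theorem 5.2(i) gives a homeomorphism $\Theta$ with
$$\Theta=f\text{ on }S,\qquad|\Theta-\mathrm{id}|\le\min\{1/2,\ \epsilon/(4L)\}.$$
Then $u_0\circ\Theta$ is a continuous injection on the $\frac12$-neighborhood of $O\cup Q$, and it equals $g_0$ on $S$. Theorem 5.2(ii) gives a smooth embedding $G_0$ of this neighborhood with $G_0=g_0$ on $\overline{O'}$ and $|G_0-u_0|\le\epsilon/2$. On the compact set $\overline{O'\cup Q}$, the map $G_0$ is bi-Lipschitz and has bounded derivatives of all orders.

Now fix $\Lambda$. After a translation of the target, we may assume that $u$ vanishes at the center of $B$. By the Arzelà–Ascoli theorem, the pairs $(u,g)$ in the statement then form a compact subset of $C(B)\times C^\infty_{\rm loc}(O)$.

Choose $\chi\in C_c^\infty(O)$ with $\chi=1$ on $O'$. For $(u,g)$ near $(u_0,g_0)$, set
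$$G:=G_0+\chi\,(g-g_0).$$
Then $G=g$ on $O'$. On a small enough neighborhood of $(u_0,g_0)$ we have $|G-u|\le\epsilon$, and the Lipschitz constant of $\chi(g-g_0)$ is less than half the lower Lipschitz constant of $G_0$ on $\overline{O'\cup Q}$. So on that neighborhood $G$ belongs to a fixed class. Finitely many such neighborhoods cover the compact set, which determines $\Lambda'$. ∎

For $j\in\mathbb Z^n$, let $Q_j(r)=\{x:|x-j|_\infty<r\}$, and for $I\subset\mathbb Z^n$ let $U(I,r)=\bigcup_{j\in I}Q_j(r)$. Fix a smooth, even, nonnegative mollifier $\varrho$ supported in the unit ball. Convolution with $\varrho$ reproduces affine maps.

**Lemma 5.4.** *There are $\eta>0$ and $\Lambda$, depending only on $L$, with the following property. Let $I\subset\mathbb Z^n$ be finite, and let $u$ be $L$-bi-Lipschitz on a set containing the closed balls $\overline B(j,20)$, $j\in I$. Call $j\in I$* flat *if $|u-a|\le\eta$ on $Q_j(7)$ for some affine map $a$. Then there is $g$ of class $\Lambda$ on $U(I,1)$ such that*
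$$|g-u|\le\frac1{4L},\qquad g=\varrho*u\ \text{ on }Q_j(1)\text{ for every flat }j .$$

*Proof.* Number the residue classes of $\mathbb Z^n$ modulo $20$ from $1$ to $N=20^n$. Let $I_0$ be the set of flat points. Let $I_i$ consist of $I_0$ and the points of $I$ in the first $i$ classes, and put $r_i=2-i/N$.

We construct maps $g_i$ of class $\Lambda^{(i)}$ on $U(I_i,r_i)$ with $|g_i-u|\le\delta_i$, such that $g_i=g_{i-1}$ on $U(I_{i-1},r_i)$ for $i\ge1$. The map $g=g_N$ then proves the lemma.

*Choice of tolerances.* At a point $j\in I_i\setminus I_{i-1}$ we shall apply Lemma 5.3 with $B=\overline B(j,20)$ and
$$O=U(I_{i-1},r_{i-1})\cap Q_j(6),\qquad O'=U(I_{i-1},r_i)\cap Q_j(5),\qquad Q=Q_j(r_i). \tag{5.1}$$
Up to translation there are only finitely many such configurations, whatever $I$ and $I_0$ are. Set $\delta_N=1/(4L)$. Going downward, choose $\delta_{i-1}\le\delta_i$ so that Lemma 5.3 applies with $\epsilon=\delta_i$ and $\delta=\delta_{i-1}$ in all of them.

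If $|g_i-u|\le1/(4L)$, then $g_i$ satisfies the $2L$-bi-Lipschitz inequalities for pairs of points with $|x-x'|_\infty>3$. So it suffices to check these inequalities, with some constant, for *close* pairs, meaning those with $|x-x'|_\infty\le3$.

*Initial step.* Let $g_0=\varrho*u$. Its derivatives are bounded in terms of $L$. If $j$ is flat, then on $Q_j(6)$
$$|g_0-u|\le2\eta,\qquad|\nabla g_0-\nabla a|\le C\eta .$$
For small $\eta$, the map $a$ is $2L$-bi-Lipschitz, so $g_0$ is $4L$-bi-Lipschitz on $Q_j(6)$. Every close pair in $U(I_0,2)$ lies in one such cube. We fix $\eta$ so that in addition $2\eta\le\delta_0$.

*Inductive step.* For each $j\in I_i\setminus I_{i-1}$, apply Lemma 5.3 to $g_{i-1}$ and (5.1), obtaining $G_j$. Set $g_i=G_j$ on $Q_j(r_i)$, and $g_i=g_{i-1}$ on $U(I_{i-1},r_i)$. The definitions agree on overlaps, because these lie in $O'$. The cubes $Q_j(5)$ for different $j$ in one residue class are disjoint.

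A close pair in $U(I_i,r_i)$ lies either in $U(I_{i-1},r_i)$ or in one of the sets $O'\cup Q$, on which $g_i=G_j$. Hence $g_i$ belongs to a class that depends only on $L$ and $\Lambda^{(i-1)}$. ∎

### 5.2. Correction of the Jacobian

For a compact set $S$, let $S_r$ be its open $r$-neighborhood.

**Lemma 5.5.** *There are $R$ and $C$, depending only on $L$, with the following property. Let $S$ be compact and $\ell>0$. Let $u$ be $L$-bi-Lipschitz on $S_{R\ell}$ with $\det\nabla u=1$ a.e. Then there is a smooth $C$-bi-Lipschitz map $\varphi$ on $S_\ell$ with $\det\nabla\varphi=1$ and $|\varphi-u|\le C\ell$. For every $x\in S$ and every matrix $A$, it satisfies*
$$\sup_{B(x,\ell)}\big(|\nabla\varphi-A|+\ell\,|\nabla^2\varphi|\big)\le\frac{C}{|B(x,R\ell)|}\int_{B(x,R\ell)}|\nabla u-A| . \tag{5.2}$$
*If $u$ is affine on $B(x,R\ell)$, then $\varphi=u$ on $B(x,\ell)$.*

*Proof.* By scaling we take $\ell=1$. Apply Lemma 5.4 with $I=\{j:\operatorname{dist}(j,S)\le R-21\}$. The resulting map $g$ is defined on $S_{R-22}$, and its class does not depend on $R$.

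For $x\in S_{R-23}$, the linear homotopy from $u$ to $g$ avoids $u(x)$ on the unit sphere about $x$, because $|g-u|\le1/(4L)$. So $g$ has the same orientation as $u$. It follows that $\det\nabla g\ge c>0$ on $S_{R-23}$, with $c$ depending only on $L$.

**Step 1: a local flux.** Put $f=\det\nabla g-1$ and $w=w(u,g)$. Since $\det\nabla u=1$, identity (2.1) gives
$$f=\operatorname{div}w,\qquad|w|\le C|g-u| .$$
On $S_{R-24}$ define
$$v(x):=(\varrho*w)(x)+\int\varrho(z)\,z\int_0^1f(x-tz)\,dt\,dz . \tag{5.3}$$
The divergences of the two terms are $\varrho*f$ and $f-\varrho*f$, so $\operatorname{div}v=f$. The field $v$ is smooth, and its derivatives are bounded in terms of $L$.

**Step 2: the flow.** For $0\le t\le1$, let $X_t=-v/(1+tf)$. The denominator is at least $\min\{1,c\}$, so the $C^2$ norm of $X_t$ is bounded by a constant $C_1$ that depends only on $L$. We now fix $R=C_1+30$.

Multiply $X_t$ by a cutoff with values in $[0,1]$ and uniformly bounded derivatives, equal to one on $S_{R-26}$ and supported in $S_{R-24}$. Let $\psi_t$ be the flow of the resulting field. It is uniformly bi-Lipschitz on $\mathbb R^n$, has bounded second derivatives, and moves points by at most $C_1$.

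Trajectories that start in $S_1$ stay where the cutoff equals one. Along them,
$$\frac{d}{dt}\Big[\big(1+tf(\psi_t)\big)\det\nabla\psi_t\Big]=\big[f+\operatorname{div}\big((1+tf)X_t\big)\big](\psi_t)\,\det\nabla\psi_t=0 .$$
Hence $\varphi:=g\circ\psi_1$ has Jacobian one on $S_1$. It is $C$-bi-Lipschitz, and $|\varphi-u|+|\nabla^2\varphi|\le C$.

**Step 3: the local estimate.** Let $\beta$ be the mean value of $|\nabla u-A|$ on $B(x,R)$, and let $\beta_0\le1$ be a small constant. Note that $|A|\le C+\beta$. If $\beta\ge\beta_0$, then (5.2) follows from the bounds just proved.

Suppose that $\beta<\beta_0$. The Poincaré inequality gives an affine map $a$ with $\nabla a=A$ and $\|u-a\|_{L^1(B(x,R))}\le C\beta$. Since $u-a$ is $C$-Lipschitz,
$$\|u-a\|_{L^\infty(B(x,R))}\le C\beta^{1/(n+1)} .$$
For small $\beta_0$, every lattice point within distance $R-21$ of $x$ is therefore flat, and $g=\varrho*u$ on $B(x,R-22)$. On that ball,
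$$\|g-a\|_{C^3}+\|g-u\|_{L^1}\le C\beta .$$
Also $|\det A-1|\le C\beta$, because $\det\nabla u=1$. Thus $\|f\|_{C^2}+\|w\|_{L^1}\le C\beta$ on the same ball.

By (5.3), the $C^2$ norm of $X_t$ on $B(x,R-26)$ is at most $C\beta$. Hence $\|\psi_1-\mathrm{id}\|_{C^2(B(x,1))}\le C\beta$. Finally,
$$\varphi-a=(g-a)\circ\psi_1+A(\psi_1-\mathrm{id})$$
is $O(\beta)$ in $C^2(B(x,1))$. This proves (5.2), and the case $\beta=0$ gives the last assertion. ∎

### 5.3. Treatment of the boundary

Lemma 5.5 needs room around $\overline\Omega$. The next lemma provides it without spoiling the constraint; its proof is in the appendix.

**Lemma 5.6.** *There are a smooth vector field $X$ on $\mathbb R^n$, bounded together with its derivatives, and constants $\gamma\in\mathbb R$ and $\kappa>0$, such that $\operatorname{div}X=\gamma$ near $\overline\Omega$ and the flow $\Phi_t$ of $X$ satisfies*
$$\operatorname{dist}\big(\Phi_t(\overline\Omega),\mathbb R^n\setminus\Omega\big)\ge\kappa t\qquad\text{for small }t>0.$$

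*Proof of Theorem 5.1.* For small $t$, the map $\Phi_t$ is $2$-bi-Lipschitz, $\nabla\Phi_t=I+O(t)$, and $\det\nabla\Phi_t=e^{\gamma t}$ near $\overline\Omega$. Let $S=\overline\Omega$, and define
$$u^t:=e^{-\gamma t/n}\,u\circ\Phi_t\quad\text{in case (i)},\qquad u^t:=\Phi_t\circ\bar u\circ\Phi_t^{-1}\quad\text{in case (ii)}.$$
In both cases $u^t$ is defined on $S_{\kappa t/2}$, has Jacobian one, and is bi-Lipschitz with a constant depending only on $L$. Also $|u^t-u|\le Ct$ on $\Omega$. In case (ii), $u^t$ is the identity within distance $\kappa t$ of $\partial\Omega$.

Let $D=\Omega$ in case (i). In case (ii), let $D=\mathbb R^n$ and write $u$ for $\bar u$. For smooth $Z$, integration along the flow gives $\|Z\circ\Phi_{\pm t}-Z\|_{L^p}\le Ct\|\nabla Z\|_{L^p}$. The chain rule and a change of variables therefore yield
$$\|\nabla u^t-Z\|_{L^p(S_{\kappa t/2})}\le C\big(t+\|\nabla u-Z\|_{L^p(D)}+t\|\nabla Z\|_{L^p(\mathbb R^n)}\big). \tag{5.4}$$

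Let $\ell=Mh$, where $M\ge3$ is a constant to be chosen, and let $t=2R\ell/\kappa$. Let $\varphi_h$ be the map given by Lemma 5.5 for $u^t$. It is $C$-bi-Lipschitz with $C$ independent of $M$. In case (ii), it is the identity near $\partial\Omega$.

If $\Omega$ is a polytope, (5.2) shows that the oscillation of $\nabla\varphi_h$ on $\omega_T$ satisfies
$$\varepsilon_T\le Ch\sup_{B(x,\ell)}|\nabla^2\varphi_h|\le C/M\qquad(x\in T).$$
Choose $M$ so large that Theorem 4.1 applies, and set $u_h=\Pi_h\varphi_h$. The geodesic and Euclidean distances in $\Omega$ are equivalent, so $u_h-\varphi_h$ has Lipschitz constant at most $C/M$. After increasing $M$, the map $u_h$ is therefore injective. In case (ii), $u_h=\mathrm{id}$ on $\partial\Omega$ by Theorem 4.1(iii). The two $L^\infty$ bounds are now clear.

For the last estimate, apply (5.2) with $A=Z(x)$ and use Theorem 4.1(ii). For $v=\varphi_h$ or $v=u_h$, and almost every $x\in\Omega$,
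$$|\nabla v(x)-Z(x)|\le\frac{C}{|B(x,R\ell)|}\int_{B(x,R\ell)}\big(|\nabla u^t-Z|+|Z-Z(x)|\big).$$
Taking $L^p$ norms gives
$$\|\nabla v-Z\|_{L^p(\Omega)}\le C\big(\|\nabla u^t-Z\|_{L^p(S_{R\ell})}+\ell\|\nabla Z\|_{L^p(\mathbb R^n)}\big).$$
Since $R\ell=\kappa t/2$ and $t\le Ch$, the result follows from (5.4) by taking the infimum over $Z$. ∎

## 6. Convergence in Finite Elasticity

Consider the energy
$$E(v)=\int_\Omega W(\nabla v)+P(x,v)\,dx .$$
The stored energy $W$ is continuous on the matrices of determinant one, and the load potential $P$ is continuous on $\overline\Omega\times\mathbb R^n$. The discrete problem is to minimize $E$ over $\mathcal A_h:=\mathcal M_h\cap\mathcal A$. By Lemma 2.2, every discrete deformation is a volume-preserving homeomorphism, so no element can be inverted.

**Theorem 6.1.** *Let $n\in\{2,3\}$. The energy attains its minimum on $\mathcal A_h$, and*
$$\lim_{h\to0}\ \min_{\mathcal A_h}E=\inf_{\mathcal A}E .$$
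*The discrete minimizers do not change if a continuous function $\Psi(v)$ of the deformed position is added to $P$.*

*Proof.* The set $\mathcal A_h$ contains the identity. Its members are parametrized by admissible face points and by nodal values in $\overline\Omega$, subject to closed conditions. The parameter set is compact, and $E$ is continuous on it, so the minimum is attained.

Since $\mathcal A_h\subset\mathcal A$, the minimum is at least $\inf_{\mathcal A}E$. Conversely, for $u\in\mathcal A$, Theorem 5.1(ii) gives $u_h\in\mathcal A_h$ converging uniformly to $u$, with bounded gradients that converge in measure. Thus $E(u_h)\to E(u)$.

Finally, $\int_\Omega\Psi(v)\,dx=\int_\Omega\Psi\,dx$ for all $v\in\mathcal A$, by a change of variables. ∎

The last assertion is a nonlinear form of pressure robustness. It applies, for example, to gravity of any strength acting on a homogeneous body.

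For rates we take $n=3$ and
$$W(A)=\frac\mu2|A|^2+W_1(N(A)),\qquad N(A):=(A,\operatorname{cof}A),$$
where $\mu>0$ and $W_1$ is convex and $C^2$. This class includes the neo-Hookean and Mooney–Rivlin materials. We assume that $P$ has two continuous derivatives in $v$.

Given a pressure $\pi$, set
$$\mathcal L(v)=E(v)-\int_\Omega\pi\,(\det\nabla v-1)\,dx .$$
We call $u\in\mathcal A\cap W^{2,\infty}$ a *stable equilibrium* if there is $\pi\in W^{1,\infty}(\Omega)$ such that $\mathcal L'(u)=0$ on $H_0^1$ and
$$\mathcal L''(u)[w,w]>0\quad\text{for all nonzero }w\in H^1_0(\Omega;\mathbb R^3)\text{ with }\operatorname{cof}\nabla u:\nabla w=0 .$$
This is the usual condition of linearized stability. Neither $u-\mathrm{id}$ nor $\pi$ is assumed small.

**Theorem 6.2.** *Let $u$ be a stable equilibrium, and let the meshes be quasi-uniform. There is $\delta>0$ such that, for small $h$, the energy has a minimizer on $\{v\in\mathcal A_h:\|v-u\|_{L^\infty}\le\delta\}$. Every such minimizer $u_h$ satisfies*
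$$\|u-u_h\|_{H^1(\Omega)}\le Ch,\qquad\|u-u_h\|_{L^\infty(\Omega)}\le Ch^{1/2}.$$
*In particular, $u_h$ is a local minimizer of $E$ on $\mathcal A_h$.*

Because $\mathcal A_h\subset\mathcal A$, stability has to be checked only for the continuous problem. The next lemma does this by a compactness argument of the kind used for strong local minimizers [12].

**Lemma 6.3.** *There are $\delta,c>0$ such that*
$$E(v)-E(u)\ge c\|\nabla(v-u)\|_{L^2}^2\qquad\text{for all }v\in\mathcal A\text{ with }\|v-u\|_{L^\infty}\le\delta .$$

*Proof.* We use two consequences of the divergence form of minors. If $\Sigma$ is a Lipschitz matrix field, then
$$q_\Sigma(w):=\int_\Omega\Sigma:\operatorname{cof}\nabla w$$
is a sum of integrals of the form $\int\partial\Sigma\,w\,\partial w$. So $q_\Sigma$ is weakly sequentially continuous on $H_0^1$, and $|q_\Sigma(w)|\le C\|w\|_{L^2}\|\nabla w\|_{L^2}$. If $\zeta$ and $e$ are Lipschitz and $e=0$ on $\partial\Omega$, then
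$$\Big|\int_\Omega\zeta\det\nabla e\Big|\le C\|\nabla\zeta\|_{L^\infty}\|e\|_{L^\infty}\|\nabla e\|_{L^2}^2 . \tag{6.1}$$

Suppose the lemma is false. Then there are $v_j=u+e_j\in\mathcal A$ with $\|e_j\|_{L^\infty}\to0$ and $\alpha_j:=\|\nabla e_j\|_{L^2}>0$ such that
$$\limsup\alpha_j^{-2}\big(E(v_j)-E(u)\big)\le0 .$$
We may assume that $w_j=e_j/\alpha_j$ converges to some $w$, weakly in $H_0^1$ and strongly in $L^2$. We may also assume that either $\alpha_j\to0$ or $\inf\alpha_j>0$. In the second case $w=0$.

The constraint on $v_j$ reads
$$\operatorname{cof}\nabla u:\nabla e_j+\nabla u:\operatorname{cof}\nabla e_j+\det\nabla e_j=0 .$$
If $\alpha_j\to0$, divide by $\alpha_j$, test with a smooth function, and use the two bounds above. This gives $\operatorname{cof}\nabla u:\nabla w=0$, which therefore holds in both cases.

Let $N_0=N(\nabla u)$ and $\xi_j=N(\nabla v_j)-N_0$, and put
$$\mathcal R(\xi)=W_1(N_0+\xi)-W_1(N_0)-DW_1(N_0)\xi\ \ge0 .$$
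Let $\Sigma$ be the derivative of $W_1$ in its second argument at $N_0$, minus $\pi\nabla u$. This field is Lipschitz. Since $E=\mathcal L$ on $\mathcal A$ and $\mathcal L'(u)=0$, expansion of the cofactor and the determinant, together with (6.1), gives
$$\frac{E(v_j)-E(u)}{\alpha_j^2}=\frac\mu2+\alpha_j^{-2}\int_\Omega\mathcal R(\xi_j)+q_\Sigma(w)+\frac12\int_\Omega P_{vv}(x,u)[w,w]+o(1). \tag{6.2}$$

Set $\xi=DN(\nabla u)\nabla w$. We claim that
$$\liminf\alpha_j^{-2}\int_\Omega\mathcal R(\xi_j)\ge\frac12\int_\Omega D^2W_1(N_0)[\xi,\xi]. \tag{6.3}$$
This is clear if $w=0$, so let $\alpha_j\to0$. Then
$$\alpha_j^{-1}\xi_j=DN(\nabla u)\nabla w_j+\alpha_j(0,\operatorname{cof}\nabla w_j)$$
converges to $\xi$ weakly in $L^1$. For any bounded field $Y$, convexity gives
$$\mathcal R(\xi_j)\ge\mathcal R(\alpha_jY)+D\mathcal R(\alpha_jY)(\xi_j-\alpha_jY).$$
The left side of (6.3) is therefore at least
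$$\int_\Omega D^2W_1(N_0)[Y,\xi]-\tfrac12D^2W_1(N_0)[Y,Y].$$
Letting $Y\to\xi$ in $L^2$ proves (6.3).

By (6.2) and (6.3), the lower limit of the left side of (6.2) is at least
$$\frac12\mathcal L''(u)[w,w]+\frac\mu2\big(1-\|\nabla w\|_{L^2}^2\big).$$
Since $\|\nabla w\|_{L^2}\le1$, this is positive whether or not $w$ vanishes, a contradiction. ∎

*Proof of Theorem 6.2.* Take $\delta$ from Lemma 6.3. By Theorem 4.1, $\Pi_hu\in\mathcal A_h$ and $\|u-\Pi_hu\|_{W^{1,\infty}}\le Ch$ for small $h$. The set in the statement is thus nonempty, and a minimizer exists by compactness, as in Theorem 6.1. Lemma 6.3 and Taylor's formula give
$$c\|\nabla(u-u_h)\|_{L^2}^2\le E(u_h)-E(u)\le E(\Pi_hu)-E(u)=\mathcal L(\Pi_hu)-\mathcal L(u)\le Ch^2 .$$

Let $y_0$ be the piecewise linear interpolant of $u$ on $\mathcal T_h$. The difference $u_h-y_0$ is piecewise linear on a shape-regular quasi-uniform mesh. An inverse estimate and the Sobolev inequality yield
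$$\|u_h-y_0\|_{L^\infty}\le Ch^{-1/2}\|u_h-y_0\|_{L^6}\le Ch^{1/2}.$$
Since $\|u-y_0\|_{L^\infty}\le Ch^2$, the second estimate follows. For small $h$, the constraint $\|v-u\|_{L^\infty}\le\delta$ is therefore inactive at $u_h$. ∎

## Appendix A. Proof of Lemma 5.6

Let $\nu$ be the outward unit normal of $\Omega$. There is a smooth compactly supported field $X_0$ with $X_0\cdot\nu\le-2$ a.e. on $\partial\Omega$ [13, Lemma 1.5.1.9]. Let $\gamma$ be the mean value of $\operatorname{div}X_0$ on $\Omega$, and fix $q>n$.

Since $\Omega$ is connected, only constants annihilate $\operatorname{div}C_c^\infty(\Omega;\mathbb R^n)$. This space is therefore dense in the mean-zero functions of $L^q(\Omega)$. Choose $Y\in C_c^\infty(\Omega;\mathbb R^n)$ so that
$$r:=\operatorname{div}(X_0-Y)-\gamma$$
is small in $L^q(\Omega)$. Then choose a smooth cutoff $\chi$, equal to one near $\overline\Omega$ and supported so close to it that $\chi r$ is small in $L^q(\mathbb R^n)$.

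Let $Y_1$ be the gradient of the Newtonian potential of $\chi r$. It is smooth with bounded derivatives, and $\operatorname{div}Y_1=\chi r$. By Hölder's inequality we can arrange that $|Y_1|\le1$. The field $X=X_0-Y-Y_1$ then satisfies $\operatorname{div}X=\gamma$ near $\overline\Omega$ and $X\cdot\nu\le-1$ a.e. on $\partial\Omega$.

Near a boundary point $x_0$, write $\Omega=\{x_n>b(x')\}$ with $b$ Lipschitz. By continuity of $X$, the Lipschitz function $x_n-b(x')$ increases at a rate of at least $1/2$ in the constant direction $X(x_0)$, on a small neighborhood of $x_0$. On a smaller neighborhood, it increases at a rate of at least $1/4$ along the flow of $X$. This function is comparable to the signed distance to $\partial\Omega$. Covering $\partial\Omega$ by finitely many such neighborhoods gives $\kappa$. ∎
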